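\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\BUC}{\mathrm{BUC}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\tD}{\widetilde D}
\newcommand{\tW}{\widetilde W}
\newcommand{\hD}{\widehat D}

\title[Natural $p$-means and mean curvature flow]{\bf Natural $p$-means and the mean curvature flow \\ under a lower Ricci bound}
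\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $\RCD(K,\infty)$ space. We show that the level set mean curvature flow on $X$ exists, is unique, and is stable under measured Gromov--Hausdorff convergence of $X$. It is the case $p=1$ of the limit
$$
S_tu=\lim_{n\to\infty}M_{t/n}^n\,u,
$$
where $M_hu(x)$ is the constant closest to $u$ in the $L^p$ norm of the heat kernel issuing from $x$. We prove that this limit exists for every $1\le p<\infty$, with a rate in which $X$ enters only through $K$. On a complete manifold, the same argument gives the comparison principle for the normalized parabolic $p$-Laplace equation, and the avoidance principle for two noncompact mean curvature flows, assuming only that the Ricci curvature is bounded below.
\end{abstract}

\maketitle

\section{Introduction and main theorems}

Since the works of Evans and Spruck \cite{ES} and of Chen, Giga and Goto \cite{CGG}, it has been known that motion by mean curvature in $\RR^N$ can be continued past its singularities in a canonical way. One moves all the level sets of a function at once, by solving in the viscosity sense the case $p=1$ of the {\it normalized parabolic $p$-Laplace equation}
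\begin{equation}\label{pde}
u_t=\De u+(p-2)\,\frac{\langle\na^2u\,\na u,\na u\rangle}{|\na u|^2}.
\end{equation}

Ilmanen \cite{I1,I2} carried this theory to Riemannian manifolds (see also \cite{AJM}). Its geometric core is the {\it avoidance principle}: if $\Ric\ge K$, two flows $E_t$ and $E'_t$ should satisfy
\begin{equation}\label{avoid}
d(E_t,E'_t)\ge e^{Kt}\,d(E_0,E'_0).
\end{equation}
For weak flows, \eqref{avoid} is proved by Hershkovits and White \cite{HW} under a compactness assumption. White \cite{W} obtained it for two noncompact flows, provided the injectivity radius is positive and the curvature tensor and its first derivative are bounded.

Only $K$ appears in \eqref{avoid}. This raises the problem of {\it whether a lower Ricci bound alone makes the mean curvature flow well posed}. One would like uniqueness on every complete manifold with $\Ric\ge K$, convergence of the flows when such manifolds degenerate, and a flow on the singular limits. The natural setting is the class of $\RCD(K,\infty)$ spaces of \cite{AGS,AGMR}. It contains those manifolds and their limits, collapsed or not, as well as spaces of infinite dimension.

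For the heat equation, that is for $p=2$, this program is completed in \cite{AGS,AGMR,GMS}. In finite dimension, some stationary nonlinear problems are also understood: see Mondino and Semola \cite{MS} for minimal boundaries, and \cite{BV,SV} for the variational $p$-Laplacian. For the flow \eqref{pde} with $p\ne2$, to our knowledge, the problem has remained open. Viscosity theory rests on second order expansions, which a singular space does not provide.

\medskip

We solve the problem by means of an idea of Ishiwata, Magnanini and Wadade \cite{IMW}. They define the {\it $p$-mean} $\mu_p(u,\nu)$ of a function $u$ with respect to a measure $\nu$ by
\begin{equation}\label{var}
\|u-\mu_p(u,\nu)\|_{L^p(\nu)}=\min_{\la\in\RR}\|u-\la\|_{L^p(\nu)},
\end{equation}
and use its monotonicity and continuity to reduce its asymptotics on small balls to those of a quadratic polynomial. We take for $\nu$ the heat kernel $\nu_{x,h}$, and set
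$$
M_hu(x)=\mu_p(u,\nu_{x,h}).
$$
Thus, $M_h$ is the heat semigroup $P_h$ if $p=2$. If $p=1$, it acts on level sets as the threshold scheme of Merriman, Bence and Osher \cite{MBO}.

Convergence of that scheme is proved in \cite{E,BG} for $\RR^N$ and in \cite{LL} for closed manifolds. Schemes built on $p$-means over balls are studied in \cite{CIMW} for $\RR^N$ and in \cite{DMRS} for the Heisenberg group; see also \cite{AKPW,TRR}. These results start from a limit equation for which uniqueness is already known. Here we prove directly that the iterates form a Cauchy sequence. We write $\BUC(X)$ for the space of bounded uniformly continuous functions on $X$.

\begin{thm}\label{th:conv}
Let $1\le p<\infty$ and let $X$ be an $\RCD(K,\infty)$ space. For $u\in\BUC(X)$ and $t\ge0$, the uniform limit $S_tu=\lim_nM_{t/n}^nu$ exists. Moreover:
\begin{enumerate}[(i)]
\item $S_t$ is an order preserving semigroup of contractions of $\BUC(X)$, and $S_tu(x)$ is continuous in $(x,t)$;
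\item if $u$ is Lipschitz, then $\Lip(S_tu)\le e^{-Kt}\Lip(u)$ and, for $t\le T$,
\begin{equation}\label{rate}
\|M_{t/n}^nu-S_tu\|_\infty\le C(p,K,T)\,[\Lip(u)+\osc u]\,(t/n)^{1/18};
\end{equation}
\item if $\RCD(K,\infty)$ spaces $X_j$ converge to $X$ in the pointed measured Gromov sense, and uniformly bounded, uniformly Lipschitz functions $u_j$ on $X_j$ converge to $u$, then the corresponding flows $S^j_tu_j$ converge to $S_tu$.
\end{enumerate}
\end{thm}

The convergence of spaces in (iii) is that of \cite{GMS}, and includes pointed measured Gromov--Hausdorff convergence. All the spaces are embedded in a common one, and $u_j\to u$ means that $u_j(x_j)\to u(x)$ whenever $X_j\ni x_j\to x\in X$.

For $p=1$ we characterize $S_t$ without reference to the scheme. Let $d_E$ be the distance from a set $E$, with $d_\emptyset=\infty$. In the smooth case, the distance $\rho$ from a mean curvature flow satisfies $\rho_t\ge\De\rho+K\rho$ where it is positive. Such an inequality was taken as a definition by Soner \cite{So} and, for crystalline flows, by Chambolle, Morini and Ponsiglione \cite{CMP}. We read it as an asymptotic mean value inequality: a family $(E_t)_{t\ge0}$ of subsets of $X$ is a {\it subflow} if, for each $\de>0$,
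\begin{equation}\label{subflow}
P_hd_{E_t}(x)\le\max\{e^{-Kh}d_{E_{t+h}}(x),\de\}+o(h)\ \mbox{ as }\ h\to0,
\end{equation}
uniformly in $x$ and $t$.

\begin{thm}\label{th:mcf}
Let $X$ be an $\RCD(K,\infty)$ space and $p=1$. Any two subflows satisfy \eqref{avoid}. For a function $u$ on $X\times[0,\infty)$ with $u(\cdot,0)=u_0\in\BUC(X)$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\{u(\cdot,t)>\la\}$ and $\{u(\cdot,t)<\la\}$ are subflows for every $\la\in\RR$;
\item $u(\cdot,t)=S_tu_0$ for every $t\ge0$.
\end{enumerate}
\end{thm}

Our third result identifies $S_t$ in the smooth case.

\begin{thm}\label{th:smooth}
Let $1\le p<\infty$, let $X$ be a complete connected Riemannian manifold with $\Ric\ge K$, and let $u_0\in\BUC(X)$. If $u$ and $v$ are a bounded viscosity subsolution and supersolution of \eqref{pde} with $u(\cdot,0)\le u_0\le v(\cdot,0)$, then
$$
u(\cdot,t)\le S_tu_0\le v(\cdot,t)\ \mbox{ for all }\ t\ge0.
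$$
Moreover, $S_tu_0$ is the unique bounded viscosity solution with initial value $u_0$.
\end{thm}

As a consequence, White's theorem holds with no assumption besides $\Ric\ge K$ (Corollary \ref{cor:white}). Also, by Theorem \ref{th:conv}\,(iii), viscosity solutions of \eqref{pde} converge along every convergent sequence of such manifolds, even of unbounded dimension. We do not expect the exponent in \eqref{rate} to be sharp. For $p\ne1,2$ and singular $X$, the flow is defined by the limit, and we claim no analogue of Theorem \ref{th:mcf}.

\medskip

The proofs are guided by the following observation. The $p$-mean depends only on the distribution of $u$, and does so monotonically. By the isoperimetric inequalities of Bakry and Ledoux \cite{BL}, it can then be compared with the Gaussian $p$-mean of a function of {\it one real variable}, to which the reduction of \cite{IMW} applies. Formally, the outcome is that the distance $\rho(x,\la,t)$ from $\{u(\cdot,t)\ge\la\}$ satisfies, where it is positive,
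\begin{equation}\label{lift}
\rho_t\ge\De_x\rho+K\rho+(p-1)\,\rho_{\la\la}/\rho_\la^2.
\end{equation}
In \eqref{lift} the space $X$ enters only through its linear Laplacian, and the nonlinearity acts on a variable in which we are free to mollify.

Section \ref{sec:prop} collects the properties of $M_h$. Theorems \ref{th:conv}, \ref{th:mcf} and \ref{th:smooth} are proved in Sections \ref{sec:conv}, \ref{sec:mcf} and \ref{sec:smooth}. Two Gaussian computations are postponed to Section \ref{sec:gauss}.

\section{Properties of heat $p$-means}\label{sec:prop}

Let $(X,d,\mm)$ be an $\RCD(K,\infty)$ space, with $\mm$ of full support. We use the following facts from \cite{AGS,AGMR}. The space $X$ is a complete separable length space, and bounded sets have finite measure. A continuous Sobolev function with $|\na f|\le1$ a.e.\ is $1$-Lipschitz. The heat semigroup is symmetric and is given by $P_tf(x)=\int f\,d\nu_{x,t}$, where the $\nu_{x,t}$ are probability measures, weakly continuous in $(x,t)$, and $\nu_{x,0}=\de_x$. For $t>0$, we have $\nu_{x,t}\ll\mm$, and $P_tf$ is Lipschitz for every bounded Borel $f$.

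We denote by $Z$ a standard normal variable, by $\gamma$ its law and by $\Phi$ its distribution function, and we set
$$
\si_t^2=2\int_0^te^{-2Ks}\,ds.
$$
The next statement combines two inequalities that are known in the smooth setting \cite{BL,BGL}; see also \cite{AM}. We prove it in the present generality in Section \ref{sec:gauss}.

\begin{prop}\label{prop:gauss}
Let $t>0$, $z\in\RR$, and let $E$ be a Borel set with $\nu_{y,t}(E)\ge\Phi(-z)$. Then, for all $x\in X$ and $s\ge0$,
\begin{equation}\label{gauss}
\nu_{x,t}(\{d_E\le s\})\ge\Phi\Bigl(\frac{s-e^{-Kt}d(x,y)}{\si_t}-z\Bigr).
\end{equation}
\end{prop}

Equivalently, for every nondecreasing $\psi\ge0$ on $[0,\infty)$,
\begin{equation}\label{dom}
P_t[\psi(d_E)](x)\le\EE\,\psi\bigl([e^{-Kt}d(x,y)+\si_t(z+Z)]_+\bigr).
\end{equation}
Taking $x=y$ and $z=0$ in \eqref{gauss}, we see that a $1$-Lipschitz function $f$ differs from its median by more than $s$ with probability at most $2\Phi(-s/\si_t)$. Hence
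\begin{equation}\label{conc}
\int e^{\alpha|f-P_tf(x)|/\si_t}\,d\nu_{x,t}\le C(\alpha)\ \mbox{ for every }\ \alpha>0.
\end{equation}
The case $s=0$ of \eqref{gauss}, applied to closed balls, shows that $\nu_{x,t}$ has full support.

\medskip

We now recall some facts from \cite[Section 2]{IMW}, whose proofs apply to any probability measure $\nu$ and bounded $u$. For $p>1$, problem \eqref{var} has a unique solution, which is the zero of the decreasing function
\begin{equation}\label{char}
\la\mapsto\int H(u-\la)\,d\nu,\qquad H(s)=|s|^{p-2}s.
\end{equation}
For $p=1$ the solutions are the medians of $u$. If $u$ is continuous and $\nu=\nu_{x,t}$, the median is unique, since the support of the law of $u$ is an interval. In these cases $\mu_p$ is nondecreasing in $u$, and $\mu_p(\alpha u+c,\nu)=\alpha\mu_p(u,\nu)+c$ for all real $\alpha$ and $c$.

For $u\in\BUC(X)$ and $h>0$, we define the {\it quantile function}
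$$
f_y(z)=\max\{\la:\nu_{y,h}(\{u\ge\la\})\ge\Phi(-z)\},\quad z\in\RR.
$$
It is nondecreasing, and $f_y(Z)$ has the law of $u$ under $\nu_{y,h}$. Therefore
\begin{equation}\label{quant}
M_hu(y)=\mu_p(f_y,\gamma),
\end{equation}
where we agree that $\mu_1(f,\gamma)=f(0)$ for nondecreasing $f$.

\begin{prop}[Monotonicity]\label{prop:mono}
$M_h$ is an order preserving contraction of $\BUC(X)$, and $\Lip(M_hu)\le e^{-Kh}\Lip(u)$.
\end{prop}

\begin{proof}
$M_h$ is monotone and commutes with the addition of constants, so it is a contraction in the uniform norm. Let $u$ be Lipschitz. With $E=\{u\ge f_y(z)\}$ and $s=e^{-Kh}d(x,y)$, \eqref{gauss} gives $f_x(z)\ge f_y(z)-s\Lip(u)$. By \eqref{quant}, $M_hu(x)\ge M_hu(y)-s\Lip(u)$. Finally, bounded Lipschitz functions are dense in $\BUC(X)$.
\end{proof}

\begin{prop}[Continuity]\label{prop:cont}
Let $X_j$ and $X$ be $\RCD(K,\infty)$ spaces embedded in a common complete separable space. Assume that $\nu^j_{x_j,h_j}\to\nu_{x,h}$ weakly whenever $x_j\to x$. If the functions $u_j\in\BUC(X_j)$ are uniformly bounded and $u_j\to u\in\BUC(X)$, then $M^j_{h_j}u_j\to M_hu$.
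\end{prop}

\begin{proof}
By Skorokhod's representation, the law of $u_j$ under $\nu^j_{x_j,h_j}$ tends to that of $u$ under $\nu_{x,h}$. Thus, the functions of $\la$ minimized in \eqref{var} converge locally uniformly. Their minimizers are bounded, and the limit function has only one.
\end{proof}

\section{The convergence of iterated $p$-means}\label{sec:conv}

Since $M_h$ does not depend on $K$, in the lemmas of this section we may assume that $K=-\kappa\le0$. We fix $T>0$. Constants $C,C_0,C_1,\dots$ depend only on $p$, $K$ and $T$, and $\ve>0$ is a small parameter.

A {\it profile} is a function $W:X\times\RR\to J$, where $J$ is an open interval, such that each $W(x,\cdot)$ is an increasing $C^{1,1}_{\rm loc}$ diffeomorphism onto $J$, and
\begin{equation}\label{profile}
|W_{rr}|\le e^{\kappa T}\ve^{-1}\,W_r,\qquad W(x,r)\le W(x',r+d(x,x')).
\end{equation}
If $D(x,\cdot)$ is the inverse of $W(x,\cdot)$, the second condition says that each $D(\cdot,\la)$ is $1$-Lipschitz. The first one implies that
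\begin{equation}\label{harn}
W_r(x,r')\le e^{C|r-r'|/\ve}\,W_r(x,r).
\end{equation}

We shall attach to each profile an approximate solution of the equation behind \eqref{lift}. For $0\le s\le\ve^{10}$, let
$$
W^s(x,r)=\EE\,W\bigl(x,r+\sqrt{\ve^{12}+2(p-1)s}\;Z\bigr).
$$
This is a profile with the same $J$, and $\partial_sW^s=(p-1)W^s_{rr}$. By \eqref{harn}, $W^s_r$ is comparable to $W_r$ and $|W^0-W|\le C\ve^{11}W_r$. Differentiating the Gaussian kernel, we also get $|\partial_r^{2+i}W^s|\le C\ve^{-1-6i}\,W^s_r$ for $i=0,1,2$.

Let $D^s$ be the inverse of $W^s$, and let $k^s(x,\la)$ be the value of $W^s_{rr}/W^s_r$ at $(x,D^s(x,\la))$. The bounds above give
\begin{gather}
\partial_sD^s=-(p-1)k^s,\qquad D^s_{\la\la}=-k^s(D^s_\la)^2,\qquad |D^0-D|\le C\ve^{11},\label{D}\\
|k^s|\le C\ve^{-1},\qquad |k^s_\la|\le C\ve^{-7}D^s_\la,\qquad |\partial_sk^s|\le C\ve^{-13}.\label{k}
\end{gather}
Our first lemma says that the heat flow in $x$ almost commutes with the nonlinear flow in $\la$.

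\begin{lem}\label{lm:comm}
Let $s,t\in[0,\ve^{10}]$ and $x\in X$. Then $F(\la)=P_t[D^s(\cdot,\la)](x)$ is an increasing $C^3$ diffeomorphism of $J$ onto $\RR$, and $k_F=-F''/(F')^2$ satisfies
$$
\bigl|k_F(\la)-P_t[k^s(\cdot,\la)](x)\bigr|\le C\ve,\qquad |k_F|\le C\ve^{-1},\qquad |k_F'|\le C\ve^{-7}F'.
$$
\end{lem}

\begin{proof}
By \eqref{conc} and monotone convergence, $F$ is an increasing homeomorphism onto $\RR$. Given $\la\in J$, choose $\la'$ with $F(\la')=F(\la)+\ve^3$. The function $\de=D^s(\cdot,\la')-D^s(\cdot,\la)$ is positive, $2$-Lipschitz, and has mean $\ve^3$ under $\nu=\nu_{x,t}$. By \eqref{harn} for $W^s$,
$$
(\la'-\la)\,D^s_\la(\cdot,\la)=\int_0^\de\frac{W^s_r(\cdot,D^s(\cdot,\la)+r)}{W^s_r(\cdot,D^s(\cdot,\la))}\,dr=\de+O\bigl(\ve^{-1}\de^2e^{C\de/\ve}\bigr).
$$
Since $\si_t\le C\ve^5$, \eqref{conc} shows that the right-hand side differs from $\ve^3$ by at most $C\ve^5$ in $L^3(\nu)$.

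On $[\la,\la']$, $D^s_\la$ is dominated by $e^{C\de/\ve}D^s_\la(\cdot,\la)\in L^3(\nu)$. Moreover, $|D^s_{\la\la\la}|\le C\ve^{-7}(D^s_\la)^3$ by \eqref{D} and \eqref{k}. We may thus differentiate $F$ three times under the integral sign, and $Y=D^s_\la(\cdot,\la)/F'(\la)$ satisfies $\|Y-1\|_{L^3(\nu)}\le C\ve^2$. The conclusion follows from \eqref{k} and
$$
k_F=\int k^s\,Y^2\,d\nu,\qquad \frac{|k_F'|}{F'}\le\frac{|F'''|}{(F')^3}+2k_F^2\le C\ve^{-7}\int Y^3\,d\nu+2k_F^2.
$$
\end{proof}

We set
$$
\tD(x,\la,t)=P_t[D^t(\cdot,\la)](x),
$$
and denote by $\tW(x,\cdot,t)$ the inverse of $\tD(x,\cdot,t)$. The map $W\mapsto\tW$ commutes with translations in $r$, with the addition of constants, and with the reflection $W(x,r)\mapsto-W(x,-r)$.

For $0<\tau\le\ve^{10}$, we call a pair $(u,u')$ of bounded functions a {\it $\tau$-step} if, for every profile $W$ such that
\begin{equation}\label{below}
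u(y)\le W(x,d(x,y))\ \mbox{ for all }\ x,y\in X,
\end{equation}
we have, for all $x,y\in X$,
\begin{equation}\label{step}
u'(y)\le\tW\bigl(x,\max\{e^{\kappa\tau}d(x,y),\ve\}+C_0\ve^{11},\tau\bigr)+C_0\ve^{11}.
\end{equation}
Here $C_0$ is fixed, large enough for Lemmas \ref{lm:step} and \ref{lm:visc} to hold. The properties of the $p$-mean enter through the next lemma.

\begin{lem}\label{lm:step}
Let $m$ be a positive integer, $\ve\le\ve_0(m,p,K,T)$, $\ve^{17}/m\le h\le\ve^{17}$ and $\tau=nh\le\ve^{10}$. If $u\in\BUC(X)$ and $\osc u\le1$, then $(u,M_h^nu)$ is a $\tau$-step.
\end{lem}

\begin{proof}
Assume \eqref{below}. Let $\beta=C_1\ve^{10}$ and $L=\log(1/\beta)$, and set
$$
u_j=M_h^ju,\quad b_j=e^{\kappa jh},\quad r_j=4jL\sqrt h,\quad e_j=C_2(\ve^{11}+jh\ve),
$$
with $C_1$ and $C_2$ to be chosen. We claim that, for $0\le j\le n$ and all $x,y$,
\begin{equation}\label{ind}
u_j(y)\le\tW\bigl(x,\max\{b_jd(x,y),r_j\}+e_j,jh\bigr)+j\beta^2.
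\end{equation}
This implies \eqref{step}, because $r_n\le4L\sqrt m\,\ve^{3/2}\le\ve$ and $n\beta^2\le\ve^{11}$ for small $\ve$. For $j=0$, \eqref{ind} follows from \eqref{D}.

Suppose that \eqref{ind} holds for some $j<n$, and fix $x$ and $y$. Let $f$ be the quantile function of $u_j$ under $\nu_{y,h}$, and set
$$
F(\la)=P_{(j+1)h}[D^{jh}(\cdot,\la)](x),\quad R=\max\{b_{j+1}d(x,y),r_{j+1}\},\quad \varsigma=b_j\si_h.
$$
Note that $\varsigma^2=2h\,(1+O(\ve^{10}))$, so that $R\ge r_j+2L\varsigma$.

Let $|z|\le L$, $E=\{u_j\ge f(z)\}$ and $\la=f(z)-j\beta^2$. As $E$ is not empty, \eqref{ind} shows that $\la<\sup J$. If $\la\in J$, it also gives
$$
\tD(\cdot,\la,jh)\le\max\{b_jd_E,r_j\}+e_j\ \mbox{ on }\ X.
$$
We apply $P_h$ and use \eqref{dom}:
$$
F(\la)\le\EE\max\{R+\varsigma(z+Z),r_j\}+e_j\le R+\varsigma z+\varsigma\,\EE(Z-L)_++e_j.
$$
For small $\ve$, we have $\varsigma\,\EE(Z-L)_+\le h\ve$. Hence, with $R'=R+e_j+h\ve$,
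$$
f(z)-j\beta^2\le g(z):=F^{-1}(R'+\varsigma z)\ \mbox{ for }\ |z|\le L.
$$
This inequality is obvious when $\la\le\inf J$.

Now $g''/g'=\varsigma\,k_F(g)$. By Lemma \ref{lm:comm}, the square of this function and its derivative are $O(\ve^{10})$; we choose $C_1$ so that both are bounded by $\beta$. Then \eqref{quant} and Lemma \ref{lm:1d} yield
$$
u_{j+1}(y)-(j+1)\beta^2\le\la_1:=g(w),\qquad w=\tfrac{p-1}2\,\varsigma\,k_F(g(0))+C\beta L^3.
$$
For small $\ve$ we have $\varsigma\beta L^3\le h\ve$, and $|k_F(\la_1)-k_F(g(0))|\le C\ve^{-7}\varsigma|w|\le\ve$. Using Lemma \ref{lm:comm} again, we obtain
$$
F(\la_1)=R'+\varsigma w\le R'+(p-1)h\,P_{(j+1)h}[k^{jh}(\cdot,\la_1)](x)+Ch\ve.
$$
On the other hand, \eqref{D} and \eqref{k} give $D^{(j+1)h}\le D^{jh}-(p-1)hk^{jh}+Ch\ve^4$. Therefore
$$
\tD(x,\la_1,(j+1)h)\le R+e_j+Ch\ve,
$$
with $C$ independent of $C_2$. If $C_2\ge C$, this proves \eqref{ind} for $j+1$.
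\end{proof}

We next compare two chains of steps by placing a profile between them. This is a one-dimensional version of the interposition argument of Ilmanen \cite{I2}.

\begin{lem}\label{lm:chain}
Let $n\le3T\ve^{-10}$ and $\tau_0+\dots+\tau_{n-1}\le T$. Assume that $(u_j,u_{j+1})$ and $(-v_j,-v_{j+1})$ are $\tau_j$-steps for $0\le j<n$, and that $u_0(y)-v_0(y')\le d(y,y')$ for all $y,y'$. Then
$$
u_n\le v_n+C\ve\log(1/\ve).
$$
\end{lem}

\begin{proof}
We shall propagate the inequality
\begin{equation}\label{mod}
u_j(y)-v_j(y')\le c_j+2\omega_j\bigl(d(y,y')/2\bigr),\qquad \omega_j(s)=A_je^{b_js/\ve},
\end{equation}
where $b_j=e^{\kappa(\tau_0+\dots+\tau_{j-1})}$. Since $e^w\ge w$, it holds for $j=0$ with $A_0=\ve^{11}$ and $c_0=20\,\ve\log(1/\ve)$. Assume it for some $j$, and omit this index.

Define
$$
U(x,r)=\sup_y\,[u(y)-\omega(d(x,y)-r)],
$$
and let $W(x,\cdot)$ be the least concave majorant of $U(x,\cdot)$ {\it as a function of $\zeta=e^{br/\ve}\in(0,\infty)$}. We check that $W$ is a profile. We have $U\le\sup u-A/\zeta$, which is concave, and $U\to\sup u$ as $\zeta\to\infty$. Hence $W(x,\cdot)$ is nondecreasing, with range $(-\infty,\sup u)$.

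The function $\zeta U$ is a supremum of affine functions of $\zeta$. Thus, $\zeta W$ has a supporting line wherever $W=U$. Near any other point, $W$ is affine and nondecreasing, so that $\zeta W$ is convex there. It follows that $\zeta W$ is convex on $(0,\infty)$, and hence
$$
-2W_\zeta\le\zeta W_{\zeta\zeta}\le0
$$
in the sense of distributions. In the variable $r$, this reads $|W_{rr}|\le(b/\ve)W_r$, which also forces $W_r>0$. The second condition in \eqref{profile} holds for $U$. It passes to $W$, because translations in $r$ are dilations in $\zeta$.

By \eqref{mod} and the convexity of $\omega$, we have $U(x,r)\le v(y')+c+\omega(d(x,y')+r)$. The right-hand side is affine in $\zeta$, so it bounds $W$ as well. Consequently, for every $a\in\RR$ and all $x,y,y'$,
$$
u(y)\le W(x,d(x,y)-a)+\omega(a),\qquad -v(y')\le-W(x,a-d(x,y'))+c+\omega(a).
$$
For fixed $a$, both inequalities have the form \eqref{below}.

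Now fix $y$, $y'$ and $R>d(y,y')/2$. Choose $x$ within distance $R$ of both points, and let $a=\max\{e^{\kappa\tau}R,\ve\}+C_0\ve^{11}$. By \eqref{step},
\begin{align*}
u_{j+1}(y)&\le\tW(x,0,\tau)+\omega(a)+C_0\ve^{11},\\
-v_{j+1}(y')&\le-\tW(x,0,\tau)+c+\omega(a)+C_0\ve^{11}.
\end{align*}
We add these inequalities and let $R\to d(y,y')/2$. This gives \eqref{mod} for $j+1$, with
$$
A_{j+1}=A_je^{C\ve^{10}},\qquad c_{j+1}=c_j+C(A_{j+1}+\ve^{11}).
$$
Thus, $A_n\le C\ve^{11}$ and $c_n\le c_0+C\ve$. We conclude by taking $y=y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:conv}]
By density and homogeneity, we may assume that $u$ is Lipschitz, with $\Lip(u)+\osc u\le1$. Let $nh\le T$ and $\ve=h^{1/17}$, and split the $n$ iterations into blocks of $\lfloor\ve^{-7}\rfloor$, the last one possibly shorter. Lemma \ref{lm:step} applies on each block to the iterates of $\pm u$, with time step $h$ or $h/m$. By Lemma \ref{lm:chain},
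\begin{equation}\label{cauchy}
\|M_h^nu-M_{h/m}^{mn}u\|_\infty\le Ch^{1/18}\ \mbox{ if }\ h\le h_0(m,p,K,T).
\end{equation}
For $m=2$ we remove the restriction on $h$ by increasing $C$.

Let $t=nh$. Summing a geometric series, we see that $M_{h2^{-j}}^{n2^j}u$ converges uniformly as $j\to\infty$, to a function within $Ch^{1/18}$ of $M_h^nu$. This limit does not depend on $n$: it suffices to use \eqref{cauchy} with $m=n$ and time step $t2^{-j}$, and to let $j\to\infty$. We call it $S_tu$, and \eqref{rate} is proved. The properties in Proposition \ref{prop:mono}, with the original $K$, pass to the limit.

By Proposition \ref{prop:cont}, $M_{t/n}^nu(x)$ is continuous in $(x,t)$. By \eqref{rate}, so is $S_tu(x)$. The identity $S_{s+t}u=S_sS_tu$ follows by using a common time step when $s/t$ is rational, and by continuity in $s$ otherwise.

In the situation of (iii), the heat kernels $\nu^j_{x_j,h}$ converge weakly to $\nu_{x,h}$ whenever $x_j\to x$, by \cite[Theorem 7.7]{GMS}. Proposition \ref{prop:cont} gives $(M^j_{t/n})^nu_j\to M_{t/n}^nu$ for each $n$. Since \eqref{rate} is uniform in $j$, (iii) follows.
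\end{proof}

\section{The mean curvature flow in the metric case}\label{sec:mcf}

In this section $p=1$, and $K$ is again of arbitrary sign.

\begin{lem}\label{lm:dist}
Let $u\in\BUC(X)$, $\la\in\RR$ and $t>0$. If $S_tu(y)>\la$, then, for all $x\in X$,
\begin{equation}\label{dist}
P_td_{\{u>\la\}}(x)\le\EE\,\bigl|e^{-Kt}d(x,y)+\si_tZ\bigr|.
\end{equation}
\end{lem}

\begin{proof}
The operators $O_t\psi(a)=\EE\,\psi(e^{-Kt}a+\si_tZ)$ form a semigroup. They preserve the class of nonnegative, even, convex and Lipschitz functions $\psi$.

Choose $\la<\la'<S_tu(y)$, and let $h=t/n$ and $E^j=\{M_h^ju\ge\la'\}$. For large $n$, we have $y\in E^n$. By \eqref{quant}, $\nu_{y',h}(E^j)\ge1/2$ for every $y'\in E^{j+1}$. Hence \eqref{dom}, with $z=0$, gives
$$
P_h[\psi(d_{E^j})]\le(O_h\psi)(d_{E^{j+1}})
$$
for every $\psi$ in that class. Starting from $\psi(a)=|a|$ and iterating, we get $P_td_{E^0}\le(O_t\psi)(d_{E^n})$, which implies \eqref{dist}.
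\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mcf}]
Let $E_t$ and $E'_t$ be subflows, and let $\varrho(t)=d(E_t,E'_t)\in[0,\infty]$. We apply $P_h$ to the inequality $\varrho(s)\le d_{E_s}+d_{E'_s}$, and use \eqref{subflow} at an approximate midpoint between $E_{s+h}$ and $E'_{s+h}$. This gives
$$
\varrho(s)\le\max\{e^{-Kh}\varrho(s+h),2\de\}+o(h),
$$
uniformly in $s$. Iterating $n$ times with $h=t/n$ and letting $n\to\infty$, we find that $\varrho(0)\le\max\{e^{-Kt}\varrho(t),2\de e^{|K|t}\}$. Since $\de$ is arbitrary, \eqref{avoid} holds.

Next, (ii) implies (i). Indeed, we apply Lemma \ref{lm:dist} to $\pm S_tu_0$ over the time $h$, and observe that, for $a\ge0$,
$$
\EE\,|a+\si_hZ|\le\max\{a,\de\}+2\,\EE(\si_hZ-\de)_+=\max\{a,\de\}+o(h).
$$

It remains to show that at most one function satisfies (i). Let $u$ and $v$ be two of them, and let $\la<\la'$. The sets $\{u_0>\la'\}$ and $\{u_0<\la\}$ are at positive distance, since $u_0$ is uniformly continuous. By \eqref{avoid}, $\{u(\cdot,t)>\la'\}$ and $\{v(\cdot,t)<\la\}$ never meet. Hence $u\le v$, and $u=v$ by symmetry.
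\end{proof}

\begin{rem}
\rm
Suppose that closed balls are compact, as in every $\RCD(K,N)$ space with $N<\infty$. Given a closed set $E$, let $u_0=-\min\{d_E,1\}$ and $E_t=\{S_tu_0\ge0\}$. For continuous $u$, the functions $d_{\{u>\la\}}$ increase to $d_{\{u\ge0\}}$ as $\la\uparrow0$, so that $E_t$ is a subflow by \eqref{dist}. By \eqref{avoid}, it contains every subflow that starts from $E$. Thus, just as on a compact manifold \cite{I2}, the level set flow of $E$ is its largest subflow.
\end{rem}

\section{The comparison principle in the Riemannian case}\label{sec:smooth}

Let $X$ be a complete connected manifold of dimension $N$ with $\Ric\ge K$. With its volume measure, it is an $\RCD(K,\infty)$ space.

An upper semicontinuous $u$ on $X\times[0,\infty)$ is a {\it viscosity subsolution} of \eqref{pde} if, whenever $\phi$ is of class $C^2$ and $u-\phi$ has a local maximum at a point with $t>0$, we have there
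$$
\phi_t\le\De\phi+(p-2)\,\langle\na^2\phi\,\xi,\xi\rangle.
$$
Here $\xi=\na\phi/|\na\phi|$ if $\na\phi\ne0$; otherwise, $\xi$ is some unit vector. A function $v$ is a {\it supersolution} if $-v$ is a subsolution. As is well known, the inequality remains true when the maximum is taken only with respect to earlier times.

In the next lemma we resume the notation of Section \ref{sec:conv}.

\begin{lem}\label{lm:visc}
Let $u$ be a bounded subsolution, $\ve\le\ve_0(N,p,K,T)$, $0<\tau\le\ve^{10}$ and $t_0\ge0$. Then $(u(\cdot,t_0),u(\cdot,t_0+\tau))$ is a $\tau$-step.
\end{lem}

\begin{proof}
We take $t_0=0$, fix $o\in X$, and assume \eqref{below} for $u(\cdot,0)$. On functions of $d(\cdot,o)$, the operator in \eqref{pde} involves the metric only through $\De d(\cdot,o)$. By the Laplacian comparison theorem and Calabi's trick, we can therefore use $\eta\,e^{\Lambda t}[1+d(\cdot,o)^2]$ as a strict supersolution, for large $\Lambda$ and every $\eta>0$. It follows that $\sup u\le\sup u(\cdot,0)\le\sup J$.

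The function $\chi(x,t)=P_t[d(\cdot,o)^2](x)$ solves the heat equation. It grows quadratically in $x$, uniformly for $t\le1$, since Laplacian comparison also bounds $\int d(x,\cdot)\,d\nu_{x,t}$.

We smooth the maximum in \eqref{step} by setting
$$
\Psi(s,t)=\ve^2\log\Theta,\qquad \Theta=2\cosh(s/\ve^2)+t/\ve^{10}.
$$
For $s\ge0$ and $0\le t\le\tau$, we have $s\le\Psi\le\max\{s,\ve\}+\ve^{11}$ and
$$
\Psi_t=\ve^{-8}/\Theta,\qquad 0\le1-\Psi_s^2\le C/\Theta,\qquad 0\le\Psi_{ss}\le C\ve^{-2}/\Theta.
$$
Thus, $\psi(s,t)=\Psi(e^{\kappa t}s,t)$ satisfies
\begin{equation}\label{psi}
\psi_t-\kappa s\psi_s=\Psi_t,\qquad \psi_{ss}+\ve^{-1}|1-\psi_s^2|\le C\ve^6\,\Psi_t+C\ve^9.
\end{equation}

Let $e(x,t)=\eta\chi(x,t)+C_3(\ve^{11}+\ve t)$. It is enough to prove that, for every $\eta>0$,
$$
\theta:=\sup_{x,y\in X,\ 0\le t\le\tau}\bigl[u(y,t)-\tW\bigl(x,\psi(d(x,y),t)+e(x,t),t\bigr)\bigr]\le0.
$$
Suppose that $\theta>0$, and choose $\la_0\in J$ with $\la_0>\sup u-\theta/2$. As $\tD(x,\la_0,t)$ grows at most linearly in $x$, we have $\psi+e\ge\tD(x,\la_0,t)$ outside a compact set. Hence $\theta$ is attained at some $(\bar x,\bar y,\bar t)$. By \eqref{below} and \eqref{D}, $\bar t>0$ if $C_3$ is large.

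The function $\hD=\tD-e$ is smooth for $t>0$, and
\begin{equation}\label{touch}
\hD(x,u(y,t)-\theta,t)\le\psi(d(x,y),t),
\end{equation}
whenever the left-hand side is defined, with equality at $(\bar x,\bar y,\bar t)$. Let $k=-\hD_{\la\la}/\hD_\la^2$. By \eqref{D} and Lemma \ref{lm:comm}, $|k|\le C/\ve$ and, for large $C_3$,
\begin{equation}\label{strict}
\hD_t-\De_x\hD+(p-1)k\le-\ve.
\end{equation}

\medskip

{\bf Case $\bar x\ne\bar y$.} Let $c:[0,l]\to X$ be a minimizing geodesic from $\bar x$ to $\bar y$, with a parallel orthonormal frame $\xi_1,\dots,\xi_N$ such that $\xi_N=\dot c$. For small $w\in\RR^N$, consider the curve
$$
s\mapsto\exp_{c(s)}\Bigl(\,\sum_{i<N}w_i\,\xi_i+\frac sl\,w_N\,\xi_N\Bigr),
$$
with endpoints $x(w)$, $y(w)$ and length $\ell(w)$. The $w_i$ are normal coordinates for $y(w)$. At $w=0$, the variation formulas give $\ell_N=1$, $\ell_{NN}=0$, $\ell_i=0$ for $i<N$, and $\sum_{i<N}\ell_{ii}\le\kappa l$.

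By moving only $x$ in \eqref{touch}, we find that $\hD_i=0$ for $i<N$ and $\hD_{NN}\le\psi_{ss}$. Define $\phi$ near $(\bar y,\bar t)$ by
$$
\hD\bigl(x(w),\phi(y(w),t),t\bigr)=\psi(\ell(w),t).
$$
By \eqref{touch}, $\phi$ touches $u-\theta$ from above. Differentiating, we get $\phi_i=0$ for $i<N$, $\hD_\la\phi_N=\psi_s>0$, and
\begin{gather*}
\hD_\la\phi_t=\psi_t-\hD_t,\qquad \hD_\la\phi_{NN}=\psi_{ss}+k\psi_s^2,\\
\hD_\la\sum_{i<N}\phi_{ii}\le\kappa l\psi_s-\De_x\hD+\psi_{ss}.
\end{gather*}
The inequality $\phi_t\le\sum_{i<N}\phi_{ii}+(p-1)\phi_{NN}$ and \eqref{psi} then imply that
\begin{equation}\label{final}
\Psi_t\le\hD_t-\De_x\hD+(p-1)k\psi_s^2+(2N+p)\psi_{ss}.
\end{equation}

\medskip

{\bf Case $\bar x=\bar y$.} Since $\psi$ is even in $s$, the function $\psi(d(\bar x,\cdot),\bar t)$ is smooth near $\bar x$, where it has zero gradient and Hessian $\psi_{ss}I$. By \eqref{touch}, $\De_x\hD\le N\psi_{ss}$. The test function defined by $\hD(\bar x,\phi(y,t),t)=\psi(d(\bar x,y),t)$ gives $\Psi_t-\hD_t\le(N+p-2)\psi_{ss}$. Hence \eqref{final} holds again, with $\psi_s=0$.

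\medskip

In both cases, \eqref{psi}, \eqref{strict} and \eqref{final} yield $\Psi_t\le-\ve+CN(\ve^6\Psi_t+\ve^9)$. This is impossible for small $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
To show that $u(\cdot,t)\le S_tu_0$, we may assume, by approximation from above and homogeneity, that $\Lip(u_0)+\osc u_0\le1$. Let $\ve=(t/n)^{1/17}$, and use the blocks from the proof of Theorem \ref{th:conv}. Lemmas \ref{lm:visc}, \ref{lm:step} and \ref{lm:chain} give
$$
u(\cdot,t)\le M_{t/n}^nu_0+C\ve\log(1/\ve)
$$
for large $n$, and we let $n\to\infty$. The inequality for $v$ follows by changing signs.

It remains to prove that $S_tu_0$ is a solution. We use Perron's method. Let $w$ be the upper semicontinuous envelope of the supremum of all bounded subsolutions that are initially below $u_0$. Since $S_tu_0$ is continuous, $w\le S_tu_0$, and $w$ is the largest such subsolution. By the usual local argument (see \cite[Section 2.4]{G}), its lower semicontinuous envelope $w_*$ is a supersolution.

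If $\phi\le u_0$ is smooth and constant outside a compact set, then $w\ge\max\{\phi-\Lambda t,\inf u_0\}$ for large $\Lambda$. Hence $w_*(\cdot,0)\ge u_0$, and so $w_*\ge S_tu_0\ge w$.
\end{proof}

A {\it weak set flow}, in the viscosity formulation, is a closed set $\bigcup_{t\ge0}E_t\times\{t\}$ whose characteristic function is a subsolution of \eqref{pde} with $p=1$ (see \cite{I2,HW} for the formulation by barriers). Any smooth mean curvature flow of hypersurfaces that is properly immersed in $X\times[0,T]$, continued by the empty set, is an example.

\begin{cor}\label{cor:white}
On a complete connected manifold with $\Ric\ge K$, any two weak set flows, compact or not, satisfy \eqref{avoid}.
\end{cor}

\begin{proof}
Let $0<a<d(E_0,E'_0)$ and $u_0=(a-d_{E_0})_+$. By Theorem \ref{th:smooth},
$$
a\,\mathbf 1_{E_t}\le S_tu_0\le a\,(1-\mathbf 1_{E'_t}).
$$
Since $\Lip(S_tu_0)\le e^{-Kt}$, we conclude that $d(E_t,E'_t)\ge e^{Kt}a$.
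\end{proof}

\section{Useful Gaussian estimates}\label{sec:gauss}

The first estimate is a quantitative, one-dimensional and Gaussian version of \cite[Lemma 3.1 and Theorem 3.2]{IMW}.

\begin{lem}\label{lm:1d}
There exist $C,\beta_0>0$, depending only on $p$, such that the following holds for $0<\beta\le\beta_0$ and $L=\log(1/\beta)$. Let $g\in C^3(\RR)$, with $g'>0$, and assume that $k=g''/g'$ satisfies $k^2\le\beta$ and $|k'|\le\beta$. If $f$ is nondecreasing, $\osc f\le1$, and $f\le g$ on $[-L,L]$, then
$$
\mu_p(f,\gamma)\le g\bigl(\tfrac{p-1}2\,k(0)+C\beta L^3\bigr)+\beta^2.
$$
\end{lem}

\begin{proof}
For $p=1$, we simply have $f(0)\le g(0)$. Let $p>1$, and let $\gamma_L$ be the normalized restriction of $\gamma$ to $[-L,L]$. There is $c(p)>0$ such that $H(a+t)-H(a)\ge c(p)\,t^p$ whenever $0\le t\le1$ and $a,a+t\in[-1,1]$. Hence \eqref{char} gives
$$
\mu_p(f,\gamma)-\mu_p(f,\gamma_L)\le C\,\Phi(-L)^{1/p}\le\beta^2.
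$$

Let $\alpha=k(0)$ and $Q(z)=z+\alpha z^2/2$. Since $g'''=(k'+k^2)g'$, and $g'\le2g'(0)$ on $[-L,L]$, we have there $f\le g(0)+g'(0)(Q+C\beta L^3)$.

For $|c|\le1$, we write $Q(z)-Q(c)=(z-c)[1+\alpha(z+c)/2]$ and expand:
\begin{multline*}
\int_{-L}^LH(Q(z)-Q(c))\,d\gamma=\EE\,H(Z-c)+\tfrac{p-1}2\,\alpha\,\EE\,[H(Z-c)(Z+c)]+O(\beta)\\
=\bigl(\tfrac{p-1}2\,\alpha-c\bigr)\,\EE|Z|^p+O(\beta+c^2).
\end{multline*}
In the last equality, the shift by $c$ has been moved onto the Gaussian density. The result is negative for $c=\frac{p-1}2\alpha+C\beta$, if $C$ is large and then $\beta$ is small. By \eqref{char}, $\mu_p(Q,\gamma_L)\le Q(c)$. By monotonicity,
$$
\mu_p(f,\gamma_L)\le g(0)+g'(0)\bigl(\tfrac{p-1}2\,\alpha+C\beta L^3\bigr).
$$
The conclusion follows, with a larger $C$, because $g(w)\ge g(0)+g'(0)(w-\sqrt\beta\,w^2)$ for $|w|\le1$.
\end{proof}

For the proof of Proposition \ref{prop:gauss} we need two known inequalities. Let $E$ and $A$ be bounded Borel sets, $a_t=P_t\mathbf 1_E$, and $I=\Phi'\circ\Phi^{-1}$. The first is the reverse isoperimetric inequality of \cite{BL}, proved for $\RCD(K,\infty)$ spaces by De Ponti and Mondino \cite[Proposition 3.1]{DM}:
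\begin{equation}\label{rev}
|\na a_t|\le e^{-Kt}\si_t^{-1}\,I(a_t)\quad\mbox{a.e.}
\end{equation}
The second is the Davies--Gaffney estimate
\begin{equation}\label{dg}
\int_Aa_t\,d\mm\le e^{-d(A,E)^2/4t}\sqrt{\mm(A)\,\mm(E)}.
\end{equation}
It follows from the fact that $e^{-\alpha^2t}\|e^{\alpha\psi}a_t\|_{L^2}$ is nonincreasing in $t$, for every $\alpha$ and every bounded $1$-Lipschitz $\psi$.

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Let $G(a,\theta)=\Phi(\Phi^{-1}(a)+\theta)$, extended by continuity to $0\le a\le1$. Inequality \eqref{gauss} results from combining
\begin{equation}\label{two}
a_t(x)\ge G\bigl(a_t(y),-e^{-Kt}d(x,y)/\si_t\bigr)\quad\mbox{and}\quad P_t\mathbf 1_{\{d_E\le s\}}\ge G(a_t,s/\si_t).
\end{equation}
By monotone convergence, it suffices to prove these for bounded $E$.

For $0<\eta<1/2$, the function $a^\eta_t=\eta+(1-2\eta)a_t$ also satisfies \eqref{rev}, because $I$ is concave and nonnegative. Hence $\Phi^{-1}(a_t^\eta)$ is Lipschitz with constant $e^{-Kt}/\si_t$. Letting $\eta\to0$, we get the first inequality in \eqref{two}.

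For the second one, let $\theta_\tau=s/\si_\tau$. We have
$$
G_\theta\ge0,\qquad G_{aa}=-\theta\,G_\theta/I(a)^2,\qquad \dot\theta_\tau=-\theta_\tau\,e^{-2K\tau}/\si_\tau^2.
$$
Let $\varphi\ge0$ be bounded, with bounded support. We apply the chain rule to the Sobolev function $G(a^\eta_\tau,\theta_\tau)-G(\eta,\theta_\tau)$, and use conservation of mass for the constant term. For $0<\tau<t$, this gives
$$
\frac{d}{d\tau}\int G(a^\eta_\tau,\theta_\tau)\,P_{t-\tau}\varphi\,d\mm=\int\theta_\tau\,G_\theta\Bigl[\frac{|\na a^\eta_\tau|^2}{I(a^\eta_\tau)^2}-\frac{e^{-2K\tau}}{\si_\tau^2}\Bigr]P_{t-\tau}\varphi\,d\mm\le0.
$$
Integrating and letting $\eta\to0$, we obtain
$$
\int G(a_t,\theta_t)\,\varphi\,d\mm\le\int G(a_\tau,\theta_\tau)\,P_{t-\tau}\varphi\,d\mm.
$$

We now let $\tau\to0$. Let $A$ be a bounded subset of $\{d_E\ge s+2\de\}$, with $\de>0$. By \eqref{dg}, $a_\tau\le e^{-(s+\de)^2/4\tau}$ on $A$, outside a set whose measure tends to zero. Where this bound holds, $\Phi^{-1}(a_\tau)+\theta_\tau\le[-\de+o(1)]/\sqrt{2\tau}$. Hence $G(a_\tau,\theta_\tau)\to0$ in measure on $A$. Since $0\le G\le1$ and $P_{t-\tau}\varphi\to P_t\varphi$ in $L^1$, we conclude that
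$$
\int G(a_t,\theta_t)\,\varphi\,d\mm\le\int_{\{d_E\le s\}}P_t\varphi\,d\mm=\int\varphi\,P_t\mathbf 1_{\{d_E\le s\}}\,d\mm.
$$
Thus, the second inequality in \eqref{two} holds almost everywhere. It holds everywhere, as both of its sides are continuous.
\end{proof}

\end{document}
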